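\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

\title[Triple ergodic averages over amenable groups]{Norm-variation of triple ergodic averages for commuting actions of amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Along rapidly growing two-sided F\o lner sequences, the ergodic averages of three commuting actions of a countable amenable group have bounded $r$-variation in $L^2$ for every $r>2$, uniformly in the group. At the critical exponent $r=2$ we lose only a power of the logarithm of the number of terms. For three commuting transformations the same holds along all lengths and for unbounded functions. For $d$ actions we obtain the range $r>2^{d-2}$. The endpoint $r=2$ remains open.
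\end{abstract}

\maketitle

\section{Introduction}

We establish norm-variation estimates, sharp up to logarithms, for three commuting actions of any countable amenable group $G$. Given commuting measure preserving actions $T_1,\dots,T_d$ of $G$ on a space $X$ and a finite nonempty set $\Phi\subset G$, put
\begin{equation}\label{avg}
M_\Phi(f_1,\dots,f_d)(x):=\frac1{|\Phi|}\sum_{t\in\Phi}\prod_{i=1}^d f_i(T_1^t\cdots T_i^tx).
\end{equation}
Let $\Phi_0,\Phi_1,\dots$ be such sets. A \emph{word of level} $l$ is a product of elements of $\bigcup_{m\le l}(\Phi_m\cup\Phi_m^{-1})$. Let $W_l$ be the set of these words of length at most $10(l+1)$, including the empty word. For $l\ge1$, let $\partial\Phi_l$ be the set of $t\in G$ such that $W_{l-1}tW_{l-1}$ meets both $\Phi_l$ and its complement. We call the sequence \emph{fast} if $|\partial\Phi_l|\le2^{-l}|\Phi_l|$ for all $l\ge 1$.

\begin{theorem}\label{thm:group}
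For each $d\ge3$ there is a constant $C$ with the following property. Let $(\Phi_n)$ be a fast sequence in a countable amenable group, let $T_1,\dots,T_d$ be commuting measure preserving actions of that group on a probability space $X$, and let $f=(f_1,\dots,f_d)$ consist of measurable functions bounded by one. Then for all $n_0<\dots<n_J$,
\begin{equation}\label{e:group}
\sum_{j=1}^J\|M_{\Phi_{n_j}}(f)-M_{\Phi_{n_{j-1}}}(f)\|_{L^2(X)}^2\le CJ^{1-2^{3-d}}\log^4(J+1).
\end{equation}
If the squares are replaced by $r$-th powers with $r>2^{d-2}$, the sum is bounded in terms of $d$ and $r$ alone. For three actions, every $r>2$ is admissible.
\end{theorem}

Every two-sided F\o lner sequence has a fast subsequence. Some growth condition is necessary, because a F\o lner sequence may alternate between two sets any finite number of times. For the usual averages over the integers we need no such condition, and the functions may be unbounded.

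\begin{theorem}\label{thm:Z}
Let $4\le p_1,p_2,p_3<\infty$ and $\sum_i1/p_i=1/2$. There is a constant $C$ with the following property. Let $S_1,S_2,S_3$ be commuting measure preserving transformations of a $\sigma$-finite measure space $X$, let $\|f_i\|_{L^{p_i}(X)}=1$, and put
\[M_n(x):=\frac1n\sum_{t=0}^{n-1}f_1(S_1^tx)f_2(S_2^tx)f_3(S_3^tx).\]
Then for all positive integers $n_0<\dots<n_J$,
\begin{equation}\label{e:Z}
\sum_{j=1}^J\|M_{n_j}-M_{n_{j-1}}\|_{L^2(X)}^2\le C\log^{10}(J+1).
\end{equation}
If the squares are replaced by $r$-th powers with $r>2$, the sum is bounded in terms of $r$ and the $p_i$ alone.
\end{theorem}

Durcik, Slav\'ikov\'a and Thiele \cite{DST} obtained the range $r>4$ for three commuting transformations and the exponents $(8,8,4)$, by an estimate with $J^{1/2}$ in place of the logarithm in \eqref{e:Z}. Together with van Doorn and Roos \cite{vD}, they later reached $r>2^{d-1}$ for $d$ transformations, answering a question of Avigad and Rute \cite{AR}. The optimal range is $r\ge2$ for one transformation \cite{JOR} and for two \cite{DKST}; see \cite{Kov} for an earlier model case. In particular, the threshold $2$ in our theorems cannot be lowered.

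It is conjectured in \cite{DST} that $r=2$ is admissible for any number of transformations. We do not prove this conjecture. For three transformations we miss it by a logarithmic factor, and for more than three by a power.

The averages \eqref{avg} were introduced by Bergelson, McCutcheon and Zhang \cite{BMZ}, who proved their norm convergence for $d=2$. For general $d$, convergence is due to Tao \cite{Tao} when $G=\Z$, and to Zorin-Kranich \cite{ZK}, building on Walsh \cite{Walsh}, for amenable groups. Austin \cite{Austin} gave another proof in the amenable case. The proof in \cite{ZK} yields uniform metastability. Fluctuation bounds for single averages along rapidly growing F\o lner sequences are due to Warren \cite{Warren}. The convergence theorems need only one-sided F\o lner sequences, whereas our proof uses invariance on both sides.

Both theorems follow by transference \cite{Cal} from an estimate on $G^d$ with counting measure. There $T_i$ is left multiplication in the $i$-th coordinate, so that $T_1^t\cdots T_i^t$ becomes
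\[D_i^tz:=(tz_1,\dots,tz_i,z_{i+1},\dots,z_d).\]
We write $\|\cdot\|$ for the $L^2$ norm of the space at hand.

\begin{theorem}\label{thm:main}
For each $d\ge3$ there is a constant $C$ with the following property. Let $R>J\ge1$ be integers and let $\Phi_0,\dots,\Phi_J$ satisfy
\begin{equation}\label{sep}
|\partial\Phi_l|\le R^{-8}|\Phi_l|\qquad(1\le l\le J).
\end{equation}
Let $f_1,\dots,f_d\colon G^d\to[-1,1]$ be finitely supported and put $\cN:=\sum_i\|f_i\|^2$. Then
\begin{equation}\label{maind}
\sum_{j=1}^J\|M_{\Phi_j}(f)-M_{\Phi_{j-1}}(f)\|^2\le CR^{1-2^{3-d}}(\log R)^4\cN.
\end{equation}
For $d=3$, the left-hand side is also at most
\begin{equation}\label{main3}
C(\log R)^4\|f_2\|\|f_3\|+CR^{-1}\cN.
\end{equation}
\end{theorem}

We now outline the proof. Following Walsh \cite{Walsh}, we split a function into a remainder and a linear combination of reducible functions. These are products whose factors can be absorbed by the other functions in the average. The splitting is done by least squares with a quadratic penalty of strength $s$, that is, by Tikhonov regularization. Proposition \ref{prop:reg} shows that the coefficients then have size $s^{-1/2}$. It also shows that the correlations of the remainder with the reducible functions have a square function of size $s^{1/2}$. Used for one function at a time, this splitting doubles the variation exponent with each additional action.

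To avoid the doubling from two to three actions, we split both $f_2$ and $f_3$, at about $\log R$ values of $s$. We pair the structured part of each function with the remainder of the other. The factors $s^{-1/2}$ and $s^{1/2}$ cancel if the resulting double average is controlled by correlations of the remainder rather than by its norm. Proposition \ref{prop:double} provides this control. Each reducible function for $f_2$ thereby calls for new reducible functions for $f_3$, and conversely. A geometric series closes this loop. The terms so obtained do not decay in $s$, which is why the argument stops short of $r=2$.

The proof of Proposition \ref{prop:double} is an energy decrement argument in the spirit of Frieze and Kannan \cite{FK}, run along all scales at once. Its logarithmic loss resembles the one in the matrix Carleson embedding theorem \cite{NPTV}. Matrix energies and resolvents also underlie the recent bounds for the triangular Hilbert transform \cite{OAI,LLWW}, although we use no result from these works. Random nested partitions replace the dyadic intervals. They come from the minimum hashing coupling of Broder \cite{Broder}, which in Proposition \ref{prop:sample} also supplies the initial reducible functions.

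The three propositions are stated in Section \ref{sec:props}. Sections \ref{sec:erg} and \ref{sec:main} deduce the theorems, and the last three sections prove the propositions.

\section{A collection of propositions on averages over $G^d$}\label{sec:props}

Except in Section \ref{sec:erg}, we fix the data of Theorem \ref{thm:main}, and the index $j$ ranges over $2\le j\le J-2$. Put
\[\eta:=R^{-8},\qquad K:=R^4,\qquad \mu_l:=|\Phi_l|^{-1}1_{\Phi_l}.\]
Implicit constants depend only on $d$.

For $0\le l\le J$ and $0\le k\le K$, let $\gamma_{l,k}\colon G\to G$ be maps with $\gamma_{l,k}(y)\in\Phi_l^{-1}y$. We call them \emph{selectors}. Let $\cP_l$ be the partition of $G$ into the level sets of $\pi_l:=\gamma_{l,0}\circ\dots\circ\gamma_{0,0}$, and write $y\sim_ly'$ for the associated equivalence relation. Then $\cP_{l-1}$ refines $\cP_l$. If $y\sim_ly'$, then $y'y^{-1}$ is a word of level $l$ and length at most $2l+2$.

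Let $\cG_j$ be the set of $z\in G^d$ such that $\gamma_{l,k}$ is constant on $W_{l-1}z_i$ for all $l>j$ and all $k,i$. For a word $t$ of level $j$ and length at most $2j+2$, both $\pi_j(tz_i)$ and $\pi_j(z_i)$ lie in $W_jz_i$. Hence for such $t$,
\begin{equation}\label{good}
tz_i\sim_{j+1}z_i\qquad(z\in\cG_j,\ 1\le i\le d).
\end{equation}
For $i\ge2$, the \emph{$(i,l)$-cell} of $z$ is $\{D_i^tz: tz_2\sim_lz_2\}$. These finite sets partition $G^d$. We write $\E_{i,l}$ for the conditional expectation with respect to this partition.

We next adapt the averages to the partitions. For $l\ge1$ put
\[\kappa_l^0(w,v):=\min\{\mu_l(w'v'^{-1}): w'\sim_{l-1}w,\ v'\sim_{l-1}v\}.\]
This equals $\mu_l(wv^{-1})$ unless $wv^{-1}\in\partial\Phi_l$, so its sum over $w$ lies in $[1-\eta,1]$. Let $\kappa_l(w,v)$ be $\kappa^0_l(w,v)$ divided by this sum. Then $\kappa_l$ depends only on the classes of its arguments in $\cP_{l-1}$, and
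\begin{equation}\label{kappa}
\begin{gathered}
\sum_w\kappa_l(w,v)=1,\qquad 0\le\kappa_l(w,v)\le2\mu_l(wv^{-1}),\\
\sum_t\sup_v|\kappa_l(tv,v)-\mu_l(t)|\le3\eta.
\end{gathered}
\end{equation}
Define
\begin{align*}
\Delta_j(g_1,\dots,g_d)(z)&:=\sum_t(\kappa_j-\kappa_{j-1})(tz_2,z_2)\prod_{i=1}^dg_i(D_i^tz),\\
A_{i,l}g(z)&:=\sum_t\kappa_l(tz_2,z_2)g(D_i^tz),\\
\widetilde A_{i,j}g(z)&:=\sum_{t:\,tz_2\sim_{j+1}z_2}(\kappa_j+\kappa_{j-1})(tz_2,z_2)g(D_i^tz).
\end{align*}
For functions $g_i$ bounded by one, \eqref{kappa} gives
\begin{equation}\label{compare}
\|(M_{\Phi_j}-M_{\Phi_{j-1}}-\Delta_j)(g_1,\dots,g_d)\|\le6\eta\|g_1\|.
\end{equation}
The operators $A_{i,j}$, $A_{i,j-1}$ and $\widetilde A_{i,j}$ have norm at most $4$ on every $\ell^p$. They are unchanged by composition with $\E_{i,j-2}$ on either side. On $\cG_j$, the restriction on $t$ in $\widetilde A_{i,j}$ is redundant by \eqref{good}.

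A \emph{dictionary} is a sequence $\Psi=(\Psi_0,\dots,\Psi_J)$ of finitely supported functions on $G^d$ with values in finite dimensional Euclidean spaces $H_0,\dots,H_J$. We also view it as one function with values in the orthogonal sum of these spaces. For a scalar function $h$ put
\[\Omega_{i,j}(h,\Psi):=\sum_{m>j}\|(\E_{i,j-2}-\E_{i,j+1})(h\Psi_m)\|^2+\sum_{m=j-2}^j\|\E_{i,j-2}(h\Psi_m)\|^2.\]

The initial dictionary is made of slices of $f_1,\dots,f_{d-1}$. For $i<d$ and $x\in G$ let
\[p_{i,x}(z):=f_i(z_1,\dots,z_i,\,xz_d^{-1}z_{i+1},\dots,xz_d^{-1}z_d),\]
and define
\[\beta_{i,l,k}(z):=p_{i,\gamma_{l,k}(z_d)}(z),\qquad \Sigma_l:=K^{-1/2}\Big(\prod_{i<d}\beta_{i,l,k}\Big)_{k=1}^K.\]
The identity $p_{i,x}(D_d^tz)=p_{i,x}(D_i^tz)$ and the definition of $\cG_j$ give
\begin{equation}\label{reducible}
\beta_{i,l,k}(D_d^tz)=\beta_{i,l,k}(D_i^tz)\qquad(z\in\cG_j,\ l>j,\ t\in\Phi_{j-1}\cup\Phi_j).
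\end{equation}

The first proposition chooses the selectors. It shows that correlations with $\Sigma$ control the contribution of the last function.

\begin{proposition}[sampling; proved in Section \ref{sec:sample}]\label{prop:sample}
The selectors can be chosen so that
\begin{gather}
\sum_j\|1_{G^d\setminus\cG_j}(M_{\Phi_j}(f)-M_{\Phi_{j-1}}(f))\|^2\lesssim R^{-1}\cN,\label{bad}\\
K^{-1}\sum_{l=0}^J\sum_{k=1}^K\|\beta_{1,l,k}\|^2\lesssim R\cN,\label{seedmass}
\end{gather}
and so that all real functions $g_j$ with $\E_{d,j-2}g_j^2\le\E_{d,j-2}f_d^2$ satisfy
\begin{equation}\label{seed}
\sum_j\|\Delta_j(f_1,\dots,f_{d-1},g_j)\|^2\lesssim\sum_j\Omega_{d,j}(g_j,\Sigma)+R^{-1}\cN.
\end{equation}
\end{proposition}

The other two propositions hold for arbitrary selectors. The next one splits a function, at each scale, into a combination of dictionary elements and a remainder.

\begin{proposition}[least squares; proved in Section \ref{sec:reg}]\label{prop:reg}
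Let $i\ge2$ and $s>0$, let $\Psi$ be a dictionary, and let $g\colon G^d\to[-1,1]$ be finitely supported. For $0\le l\le J$ there are functions $c_l\colon G^d\to\bigoplus_{m\ge l}H_m$, constant on $(i,l)$-cells, such that
\[u_l:=\langle c_l,\Psi\rangle,\qquad h_l:=g-u_l,\qquad v_j:=u_{j-2}-u_{j+2}\]
satisfy
\begin{gather}
\E_{i,l}u_l^2+\E_{i,l}h_l^2+s|c_l|^2\le\E_{i,l}g^2\le1,\label{size}\\
\sum_j\Omega_{i,j}(h_{j-2},\Psi)\lesssim s\|g\|^2,\qquad\sum_j\|v_j\|^2\lesssim\|g\|^2,\label{flux}\\
\Big\|\sum_j\min(1,\widetilde A_{i,j}v_j^2)\Big\|+\big\|\max_j\widetilde A_{i,j}g^2\big\|\lesssim\|g\|.\label{moment}
\end{gather}
\end{proposition}

For the last proposition let $d=3$ and $i\in\{2,3\}$. On $G^3$ we use coordinates $(y,w,\ell)$, where $y=z_1$ and $w=z_2$, while $\ell=z_3$ if $i=2$ and $\ell=z_2^{-1}z_3$ if $i=3$. In both cases
\[D_1^t(y,w,\ell)=(ty,w,\ell),\qquad D_i^t(y,w,\ell)=(ty,tw,\ell).\]
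A function is \emph{$(i,l)$-flat} if, in these coordinates, it depends on $w$ only through the class of $w$ in $\cP_l$. For vector valued $B$ and scalar $h$ put
\[\Delta_{i,j}(B,h)(z):=\sum_t(\kappa_j-\kappa_{j-1})(tz_2,z_2)B(D_1^tz)h(D_i^tz).\]

\begin{proposition}[double averages; proved in Section \ref{sec:double}]\label{prop:double}
Let $\varepsilon\le1/2$ be a power of two, and let $B$ be a finitely supported function on $G^3$ with values in a Euclidean space. There are a dictionary $\psi$, with each $\psi_l$ being $(i,l)$-flat, and sets $Z_j\subset G^3$, such that
\[\|\psi\|^2\le\tfrac12\|B\|^2,\qquad|Z_j|\le\varepsilon\|B\|^2,\]
and for all $j$ and all real $h\in\ell^2(G^3)$,
\begin{equation}\label{double}
\|1_{\cG_j\setminus Z_j}\Delta_{i,j}(B,h)\|^2\lesssim\log^2(1/\varepsilon)\,\Omega_{i,j}(h,\psi)+\varepsilon\|h\|^2.
\end{equation}
\end{proposition}

\section{Proof of Theorems \ref{thm:group} and \ref{thm:Z} from Theorem \ref{thm:main}}\label{sec:erg}

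By multilinearity we may assume that all functions are real. In this section implicit constants may also depend on the $p_i$.

Let $X$ be $\sigma$-finite, let $f_i\in L^2(X)$ be bounded by one, and write $T^z:=T_1^{z_1}\cdots T_d^{z_d}$. For $x\in X$ and finite $\Lambda\subset G^d$, apply Theorem \ref{thm:main} to $F_i(z):=1_\Lambda(z)f_i(T^zx)$. We have $M_{\Phi_j}(F)(z)=M_{\Phi_j}(f)(T^zx)$ whenever $D_i^tz\in\Lambda$ for all $i$ and all $t\in\Phi_j$. Integrate in $x$, use the Cauchy--Schwarz inequality in \eqref{main3}, divide by $|\Lambda|$, and let $\Lambda$ run through a left F\o lner sequence. This shows that \eqref{maind} and \eqref{main3} hold on $X$.

To prove \eqref{e:group}, let $R=J+1$. The sets $\Phi_{n_j}$ with $n_j\ge8\log_2R$ satisfy \eqref{sep}, because passing to a subsequence only shrinks the boundaries. Only $O(\log R)$ differences involve the other sets, and each has norm at most $2$. This gives \eqref{e:group}.

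Suppose that $m\ge 1$ of the differences in \eqref{e:group} exceed $\lambda$ in norm. Applying \eqref{e:group} to their endpoints gives $m\lambda^2\lesssim m^{1-2^{3-d}}\log^4(2m)$. Thus $m=O_{d,q}(\lambda^{-q})$ for every $q>2^{d-2}$. Summing over dyadic $\lambda\le2$ yields the bound for $r$-th powers. The same reasoning applies to Theorem \ref{thm:Z}, so it remains to prove \eqref{e:Z}.

For $G=\Z$, the map $D_i^t$ is translation by $t(e_1+\dots+e_i)$. The three vectors $e_1+\dots+e_i$ form a basis of $\Z^3$, and we may match them with $S_1,S_2,S_3$ in any order. Taking for $\Lambda$ large cubes in the positive octant of this basis, the transference needs no invertibility. Write $M_I$ for the average over $t$ in an interval $I$ of nonnegative integers. Then, for functions bounded by one and any $a\ne b$, the sum of the squared norms of the differences along a sequence of at most $R$ intervals satisfying \eqref{sep} is $O(\mathcal B)$, where
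\[\mathcal B:=(\log R)^4\|f_a\|\|f_b\|+R^{-1}\cN.\]
We claim that for such functions and every integer $R\ge100J$,
\begin{equation}\label{restricted}
\sum_{j=1}^J\|M_{n_j}-M_{n_{j-1}}\|^2\lesssim\mathcal B\log R.
\end{equation}

Consider first at most $J$ pairs of intervals $I_j,I_j'\subset[0,2^{b_j+1})$ of length at least $2^{a_j}/R$, where the integers $a_j,b_j\ge0$ satisfy $a_j\le b_j\le a_{j+1}$ and $b_j<b_{j+1}$. Put $q:=\lceil12\log_2R\rceil$ and $I_j'':=[0,2^{b_j+q})$. In the sequence
\[I_j,\ I_j'',\ I_{j+2q+1},\ I''_{j+2q+1},\ \dots\]
each interval has length at least $R^{10}N$, where $N$ is the largest element of the earlier ones. Its boundary has at most $80RN$ points, so \eqref{sep} holds. The same is true with $I'$ in place of $I$. Summing over the residue classes of $j$ modulo $2q+1$, we obtain
\begin{equation}\label{pairs}
\sum_j\|M_{I_j}-M_{I_j'}\|^2\lesssim\mathcal B\log R.
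\end{equation}

We now distinguish long and short jumps, as in \cite{JSW}. Put $k_j:=\lfloor\log_2n_j\rfloor$. The terms of \eqref{restricted} with $k_{j-1}<k_j$ are covered by \eqref{pairs}, with $a_j=k_{j-1}$ and $b_j=k_j$. For the others we write
\[M_{n_j}-M_{n_{j-1}}=\theta_j(M_{[n_{j-1},n_j)}-M_{[0,n_{j-1})}),\qquad\theta_j:=1-n_{j-1}/n_j.\]
The terms with $\theta_j<1/R$ contribute at most $4JR^{-2}\cN$. For each $k$, the $\theta_j$ with $k_{j-1}=k_j=k$ have sum at most one. The remaining terms with this $k$ are therefore bounded in total by a single term of \eqref{pairs} with $a_j=b_j=k$. This proves \eqref{restricted}.

Finally let $\|f_i\|_{p_i}=1$, and let $f_i^*$ be the decreasing rearrangement. Write $f_i=\sum_{m\in\Z}f_{i,m}$, where $f_{i,m}$ is the restriction of $f_i$ to $\{f_i^*(2^m)<|f_i|\le f_i^*(2^{m-1})\}$. This set has measure at most $2^m$. The numbers $b_{i,m}:=2^{m/p_i}f_i^*(2^{m-1})$ satisfy $\sum_mb_{i,m}^{p_i}\lesssim1$. For $\mathbf m\in\Z^3$, let $V_{\mathbf m}\colon X\to\R^J$ be the vector of the differences in \eqref{e:Z} for the functions $f_{i,m_i}$. Put
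\[b_{\mathbf m}:=\prod_ib_{i,m_i},\qquad\overline m:=\sum_i\frac{2m_i}{p_i},\qquad e:=\max_im_i-\min_im_i,\]
and let $P:=\max_ip_i$ and $L:=\log(J+1)$. For $1\le p\le\infty$, the triangle inequality gives
\begin{equation}\label{trivial}
\|V_{\mathbf m}\|_p\le2J^{1/2}b_{\mathbf m}2^{-\overline m/2+\min_im_i/p}.
\end{equation}
Note that $\overline m-\min_im_i\ge2e/P$. Since $p_i\ge4$, the mean of the two smallest $m_i$ is at most $\overline m$. Use these two indices as $a,b$ in \eqref{restricted}, with $R=100J2^e$. Together with \eqref{trivial} for $p=2$, this gives
\[\|V_{\mathbf m}\|^2\lesssim b_{\mathbf m}^2\min\big((L+e)^5,\,J2^{-2e/P}\big).\]
For $\mathbf m'=\mathbf m+(n,n,n)$ and $n\ge0$, the cases $p=1$ and $p=\infty$ of \eqref{trivial} give
\[|\langle V_{\mathbf m},V_{\mathbf m'}\rangle|\le4J2^{-n/2}2^{-2e/P}b_{\mathbf m}b_{\mathbf m'}.\]

On each line in $\Z^3$ parallel to $(1,1,1)$, the number $e$ is constant and $\sum b_{\mathbf m}^2\lesssim1$ by H\"older's inequality. Expand the squared norm of the sum of the $V_{\mathbf m}$ over the line. Use the first bound for $n\le2\log_2J$ and the second for larger $n$. The squared norm is then
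\[\lesssim L\min\big((L+e)^5,\,J2^{-2e/P}\big)+2^{-2e/P}.\]
There are $O(e+1)$ lines for each $e$. Summing the square roots gives $O(L^5)$, which is \eqref{e:Z}.

\section{Proof of Theorem \ref{thm:main} using Propositions \ref{prop:sample}, \ref{prop:reg} and \ref{prop:double}}\label{sec:main}

Choose the selectors by Proposition \ref{prop:sample}. The first difference and the last two are acceptable, since
\[\|M_\Phi(f)\|^2\le\|M_\Phi(f)\|_1\le\|f_2\|\|f_3\|.\]
By \eqref{compare} and \eqref{bad}, it remains to estimate $\sum_j\|1_{\cG_j}\Delta_j(f)\|^2$.

\subsection{Three functions}
We may assume that $f_2,f_3\neq0$ and that $\rho:=\|f_3\|/\|f_2\|$ lies in $[R^{-1},R]$. Otherwise \eqref{main3} follows from $\|M_\Phi(f)\|\le\min_i\|f_i\|$. Let $L:=\log R$, and let $\varepsilon$ be the largest power of two not exceeding $R^{-12}$. For $i\in\{2,3\}$ write $i':=5-i$.

We first construct dictionaries for $f_2$ and $f_3$. Fix $\alpha=(l,k)$ with $0\le l\le J$ and $1\le k\le K$. We build finite lists $a_{i,\alpha,m}$ of scalar functions, viewed as vector valued functions. At the start all lists are empty, except that
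\[a_{3,\alpha,l}=K^{-1/2}\beta_{1,\alpha}.\]
For $m=l,l-1,\dots,1$ in this order and for both $i$, apply Proposition \ref{prop:double} with index $i'$ to $B=f_1a_{i,\alpha,m}$. Append each resulting $\psi_n$ to the list $a_{i',\alpha,\min(n,m-1)}$. The lists with index $m$ are complete when stage $m$ is reached.

Each application adds at most half the squared norm of its input. Hence \eqref{seedmass} gives
\begin{equation}\label{mass}
\sum_{i,\alpha,m}\|a_{i,\alpha,m}\|^2\lesssim R\cN.
\end{equation}
Define the dictionaries $\Psi^{(2)}$ and $\Psi^{(3)}$ by
\[\Psi^{(i)}_m:=(\beta_{2,\alpha}a_{i,\alpha,m})_\alpha.\]
The components of $\Sigma_l$ are among those of $\Psi^{(3)}_l$. Every function appended to $a_{i,\alpha,m}$ is $(i,m)$-flat, and this list is empty for $m>l$. Thus \eqref{good} and \eqref{reducible} give
\begin{equation}\label{absorb}
(\beta_{2,\alpha}a_{i,\alpha,m})(D_i^tz)=\beta_{2,\alpha}(D_{i'}^tz)\,a_{i,\alpha,m}(D_1^tz)
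\end{equation}
for $z\in\cG_j$, $m>j$ and $t\in\Phi_{j-1}\cup\Phi_j$.

Let $\cG_j'$ be $\cG_j$ with the sets $Z_j$ from all these applications removed. By \eqref{mass} we have removed $O(\varepsilon R\cN)$ points. As $|\Delta_j(f)|\le2$, it suffices to work on $\cG_j'$.

Let $N:=\lceil3\log_2R\rceil$. For $0\le n\le N$, apply Proposition \ref{prop:reg} to $f_i$ and $\Psi^{(i)}$ with parameter $s_{i,n}$, where
\[s_{2,n}:=2^n,\qquad s_{3,n}:=2^n/\rho.\]
For given $j$, write $f_i=u^n_i+h^n_i$ for the resulting splitting at level $j-2$. Suppressing the argument $f_1$, we have
\begin{equation}\label{tele}
\begin{split}
\Delta_j(f_2,f_3)={}&\Delta_j(f_2,h_3^0)+\Delta_j(u_2^N,u_3^N)+\Delta_j(h_2^0,u_3^0)\\
&+\sum_{n=0}^{N-1}\big[\Delta_j(h_2^{n+1}-h_2^n,u_3^n)+\Delta_j(u_2^{n+1},h_3^{n+1}-h_3^n)\big].
\end{split}
\end{equation}
Indeed, the $n$-th summand equals $\Delta_j(u_2^n,u_3^n)-\Delta_j(u_2^{n+1},u_3^{n+1})$.

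By \eqref{seed}, \eqref{size} and \eqref{flux}, the first term satisfies
\[\sum_j\|\Delta_j(f_2,h_3^0)\|^2\lesssim s_{3,0}\|f_3\|^2+R^{-1}\cN=\|f_2\|\|f_3\|+R^{-1}\cN.\]
For the second term, the Cauchy--Schwarz inequality in $t$, \eqref{size} and \eqref{mass} give
\[\|\Delta_j(u_2^N,u_3^N)\|^2\lesssim\|u_2^N\|^2\le2^{-N}\|\Psi^{(2)}\|^2\lesssim R^{-2}\cN.\]
This is acceptable after summation in $j$.

The rest of \eqref{tele} expands into $O(L)$ terms. Each contains a structured part of some $f_i$, with parameter $s=s_{i,n}$, and a remainder of $f_{i'}$, with parameter $s'=s_{i',n'}$, where $|n-n'|\le1$. By the choice of $\rho$,
\begin{equation}\label{balance}
(s'/s)\|f_{i'}\|^2\le2\|f_2\|\|f_3\|.
\end{equation}
Fix one such term. Let $c_l,u_l,v_j$ refer to $f_i$ and let $h_l$ refer to $f_{i'}$. Write $\Delta_j[u,h]$ when $u$ occupies slot $i$ and $h$ occupies slot $i'$. Up to sign, the term equals
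\[\Delta_j[u_{j+2},h_{j-2}]+\Delta_j[v_j,h_{j-2}].\]

Let $z\in\cG_j$. Then $c_{j+2}(D_i^tz)=c_{j+2}(z)$ for all relevant $t$. By \eqref{absorb}, $\Delta_j[u_{j+2},h_{j-2}](z)$ is the inner product of $c_{j+2}(z)$ with the vector
\[\big(\Delta_{i',j}(f_1a_{i,\alpha,m},\,\beta_{2,\alpha}h_{j-2})(z)\big)_{\alpha,\ m\ge j+2}.\]
We use $|c_{j+2}|^2\le1/s$ and apply \eqref{double} for each of the at most $R^6$ pairs $(\alpha,m)$. If $\psi$ is the dictionary produced for such a pair, then $\beta_{2,\alpha}\psi_n$ is a block of components of $\Psi^{(i')}_{\min(n,m-1)}$. Different pairs give different blocks. Since $m\ge j+2$, the index $\min(n,m-1)$ equals $n$ if $n\le j$, and exceeds $j$ otherwise. Consequently
\[\|1_{\cG_j'}\Delta_j[u_{j+2},h_{j-2}]\|^2\lesssim s^{-1}L^2\,\Omega_{i',j}(h_{j-2},\Psi^{(i')})+s^{-1}R^6\varepsilon\cN.\]
Now \eqref{flux}, \eqref{balance} and $s\ge R^{-1}$ yield
\begin{equation}\label{old}
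\sum_j\|1_{\cG_j'}\Delta_j[u_{j+2},h_{j-2}]\|^2\lesssim L^2\|f_2\|\|f_3\|+R^{-4}\cN.
\end{equation}

For the part with $v_j$, put $\mathcal M:=\max_j\widetilde A_{i',j}f_{i'}^2$. On $\cG_j$, the Cauchy--Schwarz inequality and \eqref{size} give
\[|\Delta_j[v_j,h_{j-2}]|^2\le\mathcal M\,\widetilde A_{i,j}v_j^2,\qquad|\Delta_j(f)|^2\le2\mathcal M.\]
When we bound $|\Delta_j(f)|$ by the sum of the absolute values of its parts, the second inequality lets us truncate the present part at height $(2\mathcal M)^{1/2}$. By \eqref{moment}, the squares of the truncated parts sum to at most
\begin{equation}\label{new}
2\sum_z\mathcal M(z)\sum_j\min(1,\widetilde A_{i,j}v_j^2(z))\lesssim\|f_2\|\|f_3\|.
\end{equation}
The triangle inequality for the $O(L)$ terms, together with \eqref{old} and \eqref{new}, proves \eqref{main3}. This implies \eqref{maind} for $d=3$.

\subsection{More than three functions}
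Let $d\ge4$ and assume \eqref{maind} for $d-1$. Apply Proposition \ref{prop:reg} with $i=d$, $g=f_d$, $\Psi=\Sigma$ and $s=R^{1-2^{3-d}}$. In the $j$-th term split
\[f_d=h_{j-2}+v_j+u_{j+2}.\]
By \eqref{seed} and \eqref{flux}, the first two parts contribute $O(s\cN)$ in total. On $\cG_j$, \eqref{reducible} and \eqref{size} bound $|\Delta_j(f_1,\dots,f_{d-1},u_{j+2})|^2$ by
\[\frac1{sK}\sum_{l=0}^J\sum_{k=1}^K|\Delta_j(f_1\beta_{1,l,k},\dots,f_{d-1}\beta_{d-1,l,k},1)|^2.\]
For fixed $l,k$, use \eqref{compare} and apply the induction hypothesis on each slice where $z_d$ is constant. After summation over $z$ and $j$, the last display is
\[\lesssim s^{-1}R\cdot R^{1-2^{4-d}}(\log R)^4\cN=s(\log R)^4\cN.\]
This completes the proof of Theorem \ref{thm:main}.

\section{Proof of Proposition \ref{prop:sample}}\label{sec:sample}

Let $\xi_{l,k}(x)$, for all $l,k$ and $x\in G$, be independent and uniform on $[0,1]$. Let $\gamma_{l,k}(y)$ be the point of $\Phi_l^{-1}y$ at which $\xi_{l,k}$ is smallest. It is uniformly distributed on $\Phi_l^{-1}y$.

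Let $l\ge1$ and consider the sets $\Phi_l^{-1}ty$ with $t\in W_{l-1}$. If $x$ lies in their union but not in their intersection, then $yx^{-1}\in\partial\Phi_l$. If the minimum over the union is attained in the intersection, then $\gamma_{l,k}$ is constant on $W_{l-1}y$. Hence
\begin{equation}\label{hash}
\mathbb P(\gamma_{l,k}\text{ is not constant on }W_{l-1}y)\le\eta.
\end{equation}
In particular $\mathbb P(z\notin\cG_j)\lesssim RK\eta=R^{-3}$, so \eqref{bad} holds in expectation. The expectation of $\|\beta_{1,l,k}\|^2$ is $\|f_1\|^2$, so \eqref{seedmass} also holds in expectation.

For \eqref{seed}, fix $j$ and $l\in\{j-1,j\}$. Write $\E:=\E_{d,j-2}$ and $p_x:=\prod_{i<d}p_{i,x}$. Since $p_{i,z_d}(D_d^tz)=f_i(D_i^tz)$, the part of $\Delta_j(f_1,\dots,f_{d-1},g)(z)$ with kernel $\kappa_l$ is $A_{d,l}\E(gp_x)(z)$ with $x=z_d$. By Jensen's inequality, \eqref{kappa} and a change of variables, its squared norm is at most
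\[2\sum_z\sum_t\mu_l(t)|\E(gp_{t^{-1}z_d})(z)|^2=2\sum_z\langle\Gamma_zg,g\rangle.\]
Here the inner product is that of $L^2$ of the $(d,j-2)$-cell of $z$, with normalized measure, and $\Gamma_z$ is the mean of the operators $p_x\otimes p_x$ over $x\in\Phi_l^{-1}z_d$. Let $\Gamma_z'$ be their mean over $x=\gamma_{l,k}(z_d)$, $1\le k\le K$.

Suppose these $K$ selectors are all constant on $W_{l-1}z_d$. This set contains the last coordinate of each point of the cell, so
\[\langle\Gamma_z'g,g\rangle=|\E(g\Sigma_l)(z)|^2.\]
In this case let $\theta_{j,l}(z)$ be the Hilbert--Schmidt norm of $\Gamma_z-\Gamma_z'$. Otherwise let $\theta_{j,l}(z):=1$. In either case, $\E g^2\le\E f_d^2$ implies
\[\langle\Gamma_zg,g\rangle\le|\E(g\Sigma_l)(z)|^2+\theta_{j,l}(z)\,\E f_d^2(z).\]
The first term sums over $z$ to at most $\Omega_{d,j}(g,\Sigma)$. The second does not depend on $g$.

Condition on the selectors with $k=0$, which determine the cells. Then $\Gamma_z'$ is a mean of $K$ independent operators with expectation $\Gamma_z$ and Hilbert--Schmidt norm at most one. Together with \eqref{hash}, this bounds the conditional expectation of $\theta_{j,l}(z)$ by $K^{-1/2}+K\eta\le2R^{-2}$. The sum of the second terms over $z,j,l$ therefore has expectation $O(R^{-1}\cN)$.

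We have bounded the expectations of three nonnegative random variables. With positive probability, none of them exceeds four times its expectation. Any such outcome proves the proposition.

\section{Proof of Proposition \ref{prop:reg}}\label{sec:reg}

We omit the index $i$. On each cell of level $l$, let $c_l$ minimize
\[\mathcal F(c):=\E_l|g-\langle c,\Psi\rangle|^2+s|c|^2\]
over $c\in\bigoplus_{m\ge l}H_m$, and let $e_l$ be the minimal value. Then $0\le e_l\le\E_lg^2$. The minimizer is characterized by
\begin{equation}\label{normal}
(\E_l(h_l\Psi_m))_{m\ge l}=sc_l.
\end{equation}
Thus $\E_l(h_lu_l)=s|c_l|^2$, and expanding $g^2=(u_l+h_l)^2$ gives \eqref{size}. For any admissible $c$ we also get
\begin{equation}\label{quadratic}
\mathcal F(c)-\mathcal F(c_l)=\E_l|\langle c-c_l,\Psi\rangle|^2+s|c-c_l|^2.
\end{equation}
If $m<l$, then $c_l$ is admissible on each cell of level $m$. Averaging \eqref{quadratic} over these cells gives
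\begin{equation}\label{drop}
\E_l\big(|u_l-u_m|^2+s|c_l-c_m|^2\big)=e_l-\E_le_m.
\end{equation}

Let $\Pi$ be the orthogonal projection onto the functions with values in $\bigoplus_{m>j}H_m$ that are constant on cells of level $j+1$. By \eqref{normal} and $\Pi c_{j+1}=c_{j+1}$,
\begin{align*}
\Omega_j(h_{j-2},\Psi)&=s^2\|c_{j-2}-\Pi c_{j-2}\|^2\le s^2\|c_{j-2}-c_{j+1}\|^2\\
&\le s(\|e_{j+1}\|_1-\|e_{j-2}\|_1).
\end{align*}
Summation in $j$ gives the first bound in \eqref{flux}. In the same way, \eqref{drop} gives
\begin{equation}\label{carleson}
\sum_{j\le l-2}\E_lv_j^2=\sum_{j\le l-2}\E_l(e_{j+2}-e_{j-2})\le4\E_lg^2\le4.
\end{equation}
The case $l=J$ implies the second bound in \eqref{flux}.

The function $\tau_j:=\min(1,\widetilde A_jv_j^2)$ is constant on cells of level $j-2$. For $F\ge0$ and $l>k$ we have $\E_l\widetilde A_kF\le4\E_lF$. Hence \eqref{carleson} gives
\[\E_{j-2}\sum_{k\le j}\tau_k\le4+4\sum_{k\le j-4}\E_{j-2}v_k^2\le20.\]
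It follows that
\[\Big\|\sum_j\tau_j\Big\|^2\le2\sum_j\Big\langle\tau_j,\sum_{k\le j}\tau_k\Big\rangle\le40\sum_j\|\tau_j\|_1\lesssim\|g\|^2.\]
Finally,
\[\max_j\widetilde A_jg^2\le2\max_l\E_lg^2+\Big(\sum_j|\widetilde A_j(\E_{j-2}-\E_{j+1})g^2|^2\Big)^{1/2}.\]
By Doob's inequality and the orthogonality of martingale differences, the right-hand side has norm $\lesssim\|g^2\|\le\|g\|$. This proves \eqref{moment}.

\section{Proof of Proposition \ref{prop:double}}\label{sec:double}

All operations preserve the coordinate $\ell$. We carry them out for each $\ell$ and omit $\ell$ and $i$ from the notation. Let $\cS$ be the set of powers of two in $[\varepsilon,\varepsilon^{-1}]$ and let $L:=|\cS|$.

For finite $Y,I\subset G$, write $\E_Y$ and $\E_I$ for the means over $y\in Y$ and $w\in I$. For a vector valued function $F(y,w)$ define the operator norm
\[\|F\|_{Y\times I}^2:=\sup\big\{\E_I|\E_Y(F(\cdot,w)g)|^2:\ g\colon Y\to\R,\ \E_Yg^2=1\big\}.\]
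Given a list of functions $\varphi\colon Y\to\R^n$, define $\Theta g:=\E_Y(\varphi g)$ and the positive operator $P:=\Theta^*\Theta$ on $L^2(Y)$. For each $w$, minimize
\begin{equation}\label{rowenergy}
\E_Y|B(\cdot,w)-c\varphi|^2+s|c|^2
\end{equation}
over matrices $c$, where $|c|$ is the Hilbert--Schmidt norm. The remainder at the minimizer is
\begin{equation}\label{resolvent}
B^s(\cdot,w)=s(s+P)^{-1}B(\cdot,w),
\end{equation}
with operators acting on each component. The \emph{$s$-energy} of $Y\times I$ is $|Y|$ times the sum over $w\in I$ of the minimal values in \eqref{rowenergy}.

We attach a list to every box $Y\times I$ with $Y,I\in\cP_l$, for $l=J,J-1,\dots,0$. A box starts with the restriction of the list of its parent, or with the empty list if $l=J$. As long as $\|B^s\|_{Y\times I}^2>s$ for some $s\in\cS$, we pick a function $g$ attaining this norm and append $s^{1/2}g$ to the list.

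Such a step lowers the $s$-energy by at least $s|Y||I|/2$. Indeed, put $b(w):=\E_Y(B^s(\cdot,w)g)$. Keeping the old coefficients and giving the new function the coefficient $b(w)/(2s^{1/2})$ lowers \eqref{rowenergy} by $|b(w)|^2/2$. For each $s$, the total $s$-energy starts at $\|B\|^2$. It does not increase when we enlarge a list or pass from a box to its children. The process therefore ends after finitely many steps.

Let $\varphi_l$ list, on each box of level $l$, the functions appended on that box, padded with zeros. This function is $(i,l)$-flat, and the energy decrements show that the dictionary $(\varphi_l)_l$ satisfies
\begin{equation}\label{phimass}
\sum_l\|\varphi_l\|^2\le2L\|B\|^2.
\end{equation}
Let $B_l^s$ be the function given by \eqref{resolvent} for the final lists at level $l$. On each box of that level,
\begin{equation}\label{opnorm}
\|B_l^s\|_{Y\times I}^2\le s\qquad(s\in\cS).
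\end{equation}
By the triangle and Cauchy--Schwarz inequalities, \eqref{opnorm} remains true if $Y$ is a finite union of classes of $\cP_l$. As in \eqref{quadratic} and \eqref{drop}, $\|B_l^s-B_m^s\|^2$ is at most the decrease of the total $s$-energy from level $l$ to level $m<l$. Hence
\begin{equation}\label{Bvar}
\sum_j\|B_{j+1}^s-B_{j-2}^s\|^2\le3\|B\|^2.
\end{equation}

Fix $j$. On a box $Y\times I$ of level $j+1$, let $\Theta$ and $P$ belong to its final list $\varphi_{>j}:=(\varphi_l)_{l>j}$. By \eqref{resolvent}, $B^{2s}_{j+1}-B^s_{j+1}=P(2s+P)^{-1}B^s_{j+1}$. Telescoping over $s\in\cS$ gives
\[B=B_{j+1}^\varepsilon+\sum_{s<1/\varepsilon}P(2s+P)^{-1}B_{j+1}^s+P(\varepsilon^{-1}+P)^{-1}B.\]
We replace each $B_{j+1}^s$ by $B_{j-2}^s$ and call the error $E_j$. Thus $B=F_j+E_j+U_j$, where
\[F_j:=\sum_{s<1/\varepsilon}P(2s+P)^{-1}B_{j-2}^s+P(\varepsilon^{-1}+P)^{-1}B,\qquad U_j:=B_{j-2}^\varepsilon.\]
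The operators $P(2s+P)^{-1}$ are contractions, so \eqref{Bvar} implies
\begin{equation}\label{Emass}
\sum_j\|E_j\|^2\le3L^2\|B\|^2.
\end{equation}
Let $Z_j$ be the union of the rectangles $Y\times I'$, with $Y\in\cP_{j+1}$ and $I'\in\cP_{j-2}$, on which the mean of $|B|^2$ exceeds $1/\varepsilon$. Then $|Z_j|\le\varepsilon\|B\|^2$. We estimate the three parts of $B$ in turn.

\subsection{The part $F_j$}
On the box $Y\times I$ we have $F_j(y,w)=C(w)\varphi_{>j}(y)$, where the linear map $C(w)$ sends a vector $a$ to
\[\sum_{s<1/\varepsilon}\E_Y\big(B^s_{j-2}(\cdot,w)\,(2s+P)^{-1}\Theta^*a\big)+\E_Y\big(B(\cdot,w)\,(\varepsilon^{-1}+P)^{-1}\Theta^*a\big).\]
Let $I'\subset I$ be a class of $\cP_{j-2}$ such that $Y\times I'$ is not part of $Z_j$. Then $\|B\|^2_{Y\times I'}\le1/\varepsilon$. Using also \eqref{opnorm}, we obtain
\begin{equation}\label{gram}
\E_{I'}|C(w)a|^2\le L\sum_{s\in\cS}s\,\E_Y|(s+P)^{-1}\Theta^*a|^2\lesssim L|a|^2.
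\end{equation}
The last step follows by diagonalizing $\Theta\Theta^*$, since $\sum_{s\in\cS}sq/(s+q)^2\lesssim1$ uniformly in $q\ge0$.

Let $z=(y,w)\in\cG_j\setminus Z_j$ lie in $Y\times I'$. By \eqref{good}, the points $(ty,w)$ and $(ty,tw)$ lie in $Y\times I$ for $t\in\Phi_{j-1}\cup\Phi_j$. Moreover, the operator $(A_j-A_{j-1})\E_{j+1}$ vanishes at $z$. Hence $\Delta_j(F_j,h)(z)=C(w)a(z)$, where
\[a:=(A_j-A_{j-1})(\E_{j-2}-\E_{j+1})(h\varphi_{>j}).\]
The function $a$ is constant on the cell $\{(ty,tw):tw\in I'\}$ of $z$. By \eqref{good}, this cell lies in $Y\times I'$, and its second coordinate runs once through $I'$. Applying \eqref{gram} on each such cell gives
\begin{equation}\label{Fbound}
\|1_{\cG_j\setminus Z_j}\Delta_j(F_j,h)\|^2\lesssim L\sum_{l>j}\|(\E_{j-2}-\E_{j+1})(h\varphi_l)\|^2.
\end{equation}

\subsection{The part $E_j$}
For $l\in\{j-1,j\}$ define
\[\omega_{j,l}(y,w):=\big(\kappa_l(w,v)^{1/2}E_j(y,v)\big)_{v\in G}.\]
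This function is $(i,j-2)$-flat and finitely supported, and only finitely many of its components are nonzero. By \eqref{kappa}, $\|\omega_{j,l}\|=\|E_j\|$.

Put $E_{j,v}(y,w):=E_j(y,v)$. At a point with second coordinate $v$, the part of $\Delta_j(E_j,h)$ with kernel $\kappa_l$ equals
\[\sum_z\kappa_l(z_2,v)\,\E_{j-2}(hE_{j,v})(z),\]
where $z$ runs over the $D_i$-orbit of the point. Each orbit contains exactly one point for each $v$. Apply Jensen's inequality, then sum over $v$ and over the orbits. This gives
\begin{equation}\label{Ebound}
\|\Delta_j(E_j,h)\|^2\le2\sum_{l=j-1}^j\|\E_{j-2}(h\omega_{j,l})\|^2.
\end{equation}

\subsection{The part $U_j$}
Fix $l\in\{j-1,j\}$ and a cell $\{(v\zeta,v):v\in I'\}$, where $\zeta\in G$ and $I'\in\cP_{j-2}$. On this cell, the part of $\Delta_j(U_j,h)$ with kernel $\kappa_l$ equals
\[\sum_yg(y)U_j(y,v),\qquad g(y):=\kappa_l(y\zeta^{-1},v)h(y,y\zeta^{-1}).\]
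The function $g$ does not depend on $v\in I'$, and it is supported in $\Phi_lv\zeta$ for any such $v$. The classes of $\cP_{j-2}$ that meet its support lie in $W_{l-1}\Phi_lv\zeta$, which has at most $2|\Phi_l|$ points.

Apply \eqref{opnorm} with $s=\varepsilon$ on each of these classes, and then the Cauchy--Schwarz inequality. The mean square over the cell is at most
\[2\varepsilon|\Phi_l|\sum_yg(y)^2\le4\varepsilon\,(A_lh^2)(v\zeta,v).\]
Summing over the cells yields
\begin{equation}\label{Ubound}
\|\Delta_j(U_j,h)\|^2\lesssim\varepsilon\|h\|^2.
\end{equation}

To finish, define
\[\psi_l:=c_0\big(L^{-1/2}\varphi_l,\ L^{-1}\omega_{l+2,l+1},\ L^{-1}\omega_{l+2,l+2}\big),\]
omitting the last two entries when $l+2>J-2$. By \eqref{phimass} and \eqref{Emass}, a small absolute constant $c_0>0$ ensures $\|\psi\|^2\le\|B\|^2/2$. The estimates \eqref{Fbound}, \eqref{Ebound} and \eqref{Ubound} now give \eqref{double}.

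\end{document}
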